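\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}

\newcommand{\qbinom}[2]{\begin{bmatrix}#1 \\ #2\end{bmatrix}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}
\newcommand{\sS}{\mathscr S}
\newcommand{\eop}{\hfill$\square$}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newtheorem{Ex}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[A Lifting Theorem for $q$-Series]{A Lifting Theorem for
$q$-Difference Systems and the Linear Independence of Multiple
Harmonic $q$-Series}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $K$ be a number field, let $q\in K$ satisfy $0<|q|<1$, and let $F$
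be a meromorphic solution of a linear $q$-difference system over
$K(z)$. We prove that for every $\alpha\in K^\times$ outside finitely
many cosets of $q^{\Z}$, each $K$-linear relation among the components
of $F(\alpha)$ is the specialization of a relation among the components
of $F(z)$. The number of exceptional cosets is bounded explicitly.
Nothing is assumed about the Taylor coefficients of $F$, and $q$ may be
arbitrarily close to the unit circle. It follows that the interpolated
multiple harmonic $q$-series of any bounded weight take linearly
independent values outside finitely many cosets. There are similar
consequences for Lambert series and basic hypergeometric series.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:Intro}

Bradley's duality theorem~\cite{Bradley} expresses each finite multiple
harmonic $q$-series
\begin{equation}\label{ZN}
   Z_N[s_1,\dots,s_l] := \sum_{N\ge k_1\ge\cdots\ge k_l\ge 1}\;
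   \prod_{j=1}^l \frac{q^{k_j}}{[k_j]_q^{s_j}},
   \qquad [k]_q:=\frac{1-q^k}{1-q},
\end{equation}
as a sum in which $N$ enters only through a Gaussian binomial
coefficient. In that form, $q^N$ can be replaced by a complex variable
$z$. The resulting functions are the $q$-analogs, due to
Takeyama~\cite{Takeyama}, of the functions used by
Kawashima~\cite{Kawashima} to obtain relations among multiple zeta
values. If $q$ is rational, they take rational values at
$z=1,q,q^2,\dots$. We shall be concerned with the relations among their
values at other algebraic points.

The sums with $l=1$ lead to the Lambert series
\begin{equation}\label{Lambert}
   T_s(z) := \sum_{k=1}^\infty \frac{k^{s-1}q^kz^k}{1-q^k},
   \qquad |z|<1/|q|,\quad 0<s\in\Z.
\end{equation}
Erd\H{o}s~\cite{Erdos} showed that the divisor generating function
$T_1(1)$ is irrational when $1/q$ is an integer greater than $1$.
B\'ezivin~\cite{Bezivin} and Borwein~\cite{Borwein} dealt with
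$T_1(\alpha)$ for rational $\alpha\ne0$. Bundschuh and
V\"a\"an\"anen~\cite{BunVaa} allowed rational $q$ whose numerator is
small compared with its denominator. For integral $1/q$, Postelmans and
Van Assche~\cite{PosVan} proved that $1$, $T_1(1)$, $T_2(1)$ are
linearly independent, and lower bounds for the dimension spanned by the
$T_s(1)$ with $s$ odd were given in~\cite{KRZ,JouMos}. For even $s$,
the transcendence of $T_s(1)$ follows from Nesterenko's
theorem~\cite{Nesterenko} on modular forms. See~\cite{KoiYok} for
recent work on related series.

All these functions satisfy linear $q$-difference equations. For
$E$-functions, Beukers' refinement~\cite{Beukers} of the
Siegel--Shidlovskii theorem states that every relation among the values
at a nonsingular algebraic point lifts to a relation among the
functions. The same is true for Mahler
functions~\cite{Philippon,AdaFav}. For $q$-difference equations, the
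results known to us either require the equation to have a special shape
and restrict $q$, or give only a lower bound for the dimension spanned
by the values~\cite{Bezivin,AKV,AMV}. Zudilin~\cite{Zudilin} points out
that no general method is available even for the irrationality of basic
hypergeometric series with $q$-Pochhammer symbols in the numerator.

Here we prove a lifting theorem for linear relations over a number
field. It applies to every meromorphic solution of every linear
$q$-difference system and to every algebraic $q$ with $0<|q|<1$, at the
price of finitely many exceptional cosets of $q^{\Z}$. The closest
earlier work that we know is that of Bundschuh and
Waldschmidt~\cite{BunWal}, who used the Gel'fond--Schneider method to
restrict the points at which theta functions and similar functions take
values in a given number field. Our proof is also of Schneider's type,
and it uses a determinant argument in the style of
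Shidlovskii~\cite{Shidlovskii}. The new feature is that we interpolate
the relations instead of the values. The values themselves need not be
algebraic, and the relation may change from one coset to the next.

\section{Main Result}\label{sect:Main}

Throughout, $K\subset\C$ is a number field and $q\in K$ satisfies
$0<|q|<1$. We write $h$ for the absolute logarithmic Weil height, taken
projectively in the case of vectors, and put
\[
   \lambda := \frac{[K:\Q]\,h(q)}{\log(1/|q|)}\ge 1 .
\]
If $K=\Q$ and $q=a/b$ in lowest terms, then
$\lambda=\log|b|/\log|b/a|$. In particular, $\lambda=1$ if $1/q$ is an
integer. An \emph{orbit} is a coset of $q^{\Z}$ in $\C^\times$.

\begin{Def}\label{def:system}
Let $F=(f_1,\dots,f_n)^{\mathsf T}$ be a column of functions,
meromorphic on $\C^\times$, such that
\begin{equation}\label{system}
   F(qz)=A(z)F(z),\qquad A\in \mathrm{GL}_n(K(z)).
\end{equation}
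Let $\delta$ be a positive integer such that each of $A$ and $A^{-1}$
is a polynomial matrix of degree at most $\delta$ divided by a
polynomial of degree at most $\delta$. Let $m$ be the sum, over all
orbits, of the highest order of a pole of $F$ on the orbit. An orbit is
\emph{singular} if it contains a pole of $A$, $A^{-1}$ or $F$. The
other orbits, and the points on them, are \emph{regular}.
\end{Def}

By Lemma~\ref{lem:growth} below, $m$ is finite, and hence so is the
number of singular orbits.

\begin{Def}\label{def:exc}
A regular point $\alpha\in K^\times$ is \emph{exceptional} if there is
a row $c\in K^n$ with $cF(\alpha)=0$ which is not of the form
$P(\alpha)$ for any row $P\in K[z]^n$ satisfying $P(z)F(z)=0$
identically.
\end{Def}

\begin{Thm}\label{thm:main}
The exceptional points of $F$ lie in at most
\[
   16\,\lambda\,(m+\delta)\,n^5
\]
orbits.
\end{Thm}

\begin{Ex}\label{ex:Lambert}
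The function~\eqref{Lambert} continues meromorphically to $\C$ by means
of
\[
   T_s(z)=\sum_{j=1}^\infty \rho_s(q^jz),\qquad
   \rho_s(x):=\Big(x\frac{d}{dx}\Big)^{s-1}\frac{x}{1-x}.
\]
It has a pole of order exactly $s$ at each of $q^{-1},q^{-2},\dots$,
and $T_s(qz)=T_s(z)-\rho_s(qz)$. Take $F=(1,T_s)^{\mathsf T}$, so that
$n=2$ and $m=\delta=s$. The points $\alpha\in K^\times\setminus q^{\Z}$
with $T_s(\alpha)\in K$ therefore lie in at most $1024\lambda s$
orbits.
\end{Ex}

\begin{Ex}
Take $K=\Q$, $q=2/3$ and $s=1$ in Example~\ref{ex:Lambert}. Then
$\lambda=2.7095\ldots$, and
\[
   \sum_{j=1}^\infty \frac{\alpha\,2^j}{3^j-\alpha\,2^j}
\]
is irrational for every nonzero rational $\alpha\notin(2/3)^{\Z}$
outside at most $2774$ orbits.
\end{Ex}

Further consequences are collected in the next section. The
sums~\eqref{ZN} are treated in Section~\ref{sect:dual}, and
Theorem~\ref{thm:main} is proved in Section~\ref{sect:proof}.

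\section{Special Cases}\label{sect:special}

If the $f_i$ satisfy no relation, the only admissible $P$ in
Definition~\ref{def:exc} is zero.

\begin{Cor}\label{cor:indep}
If $f_1,\dots,f_n$ are linearly independent over $K(z)$, then
$f_1(\alpha),\dots,f_n(\alpha)$ are linearly independent over $K$ for
every regular $\alpha\in K^\times$ outside at most
$16\lambda(m+\delta)n^5$ orbits.
\end{Cor}

Polynomial relations of bounded degree are linear relations in a larger
system.

\begin{Cor}\label{cor:poly}
Let $e$ be a positive integer. For every regular $\alpha\in K^\times$
outside at most $16\lambda e(m+\delta)\binom{n+e}{e}^5$ orbits, each
polynomial relation over $K$ of degree at most $e$ among
$f_1(\alpha),\dots,f_n(\alpha)$ is the specialization at $z=\alpha$ of
a polynomial relation over $K[z]$ of degree at most $e$ among
$f_1,\dots,f_n$.
\end{Cor}
\noindent{\bf Proof.} The monomials of degree at most $e$ in the $f_i$
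solve a system of size $\binom{n+e}{e}$. For this system we may replace
$\delta$ by $e\delta$, the number $m$ becomes at most $em$, and there
are no new singular orbits. \eop

\begin{Cor}\label{cor:degree}
Let $f\notin\C(z)$ be meromorphic on $\C^\times$ and satisfy a
nontrivial linear $q$-difference equation with coefficients in $K(z)$.
Let $e$ be a positive integer. For every $\alpha\in K^\times$ outside
finitely many orbits, $f(\alpha)$ is not algebraic of degree at most
$e$ over $K$.
\end{Cor}
\noindent{\bf Proof.} The products of at most $e$ of the functions
$f(q^jz)$, $j\in\Z$, span a finite-dimensional space over $K(z)$. This
space is mapped onto itself by $z\mapsto qz$, so each of its bases
solves a system~\eqref{system}. An algebraic function that is
meromorphic on $\C^\times$ is rational. Hence $1,f,\dots,f^e$ are
linearly independent over $K(z)$. Extend them to a basis and apply
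Corollary~\ref{cor:indep}. \eop

\begin{Rem}
Corollary~\ref{cor:degree} applies to every basic hypergeometric series
\[
   f(z)=\sum_{k=0}^\infty z^k\prod_{j=0}^{k-1}
   \frac{(1-a_0q^j)(1-a_1q^j)\cdots(1-a_tq^j)}
        {(1-q^{j+1})(1-b_1q^j)\cdots(1-b_tq^j)}
\]
with parameters in $K$ that is not a rational function. Indeed, with
$(\sigma f)(z):=f(qz)$ we have
\[
   (1-\sigma)\prod_{i=1}^t(1-b_i\sigma/q)\,f
   =z\prod_{i=0}^t(1-a_i\sigma)\,f,
\]
and this equation continues $f$ meromorphically to $\C$.
\end{Rem}

The bound in Theorem~\ref{thm:main} involves $q$ only through
$\lambda$. We may therefore replace $q$ by a power of itself at no
cost.

\begin{Cor}\label{cor:residue}
Let $p,\ell,s$ be integers with $|p|\ge2$, $\ell\ge 2$ and $s\ge1$.
For all but at most $32s(s+1)^5$ of the integers $i$ with $0<i<\ell$,
the number $1$ and the numbers
\[
   \sum_{\substack{j,k\ge1\\ j\equiv i\bmod \ell}}\frac{k^{t-1}}{p^{jk}},
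   \qquad t=1,2,\dots,s,
\]
are linearly independent over $\Q$.
\end{Cor}
\noindent{\bf Proof.} Take $K=\Q$, $q=p^{-\ell}$ and
$F=(1,T_1,\dots,T_s)^{\mathsf T}$, so that $\lambda=1$ and
$m=\delta=s$. The components of $F$ are linearly independent over
$\C(z)$, as one sees from the orders of their poles at $q^{-j}$ for
large $j$. The displayed numbers are the $T_t(p^{\ell-i})$, and the
points $p^{\ell-i}$ lie on distinct regular orbits. \eop

\begin{Rem}\label{rem:sharp}
Exceptional points do occur. The function
\begin{equation}\label{theta}
   \theta(z):=\prod_{j=0}^\infty(1-q^jz)(1-q^{j+1}/z)
\end{equation}
has simple zeros on $q^{\Z}$ and no others, and
$\theta(qz)=-\theta(z)/z$. If $\alpha_1,\dots,\alpha_\delta\in K^\times$
lie on distinct orbits, then $\prod_i\theta(z/\alpha_i)$ solves a
system with $n=1$ and $m=0$ which has $\delta$ exceptional orbits. Thus
the linear dependence on $\delta$ in Theorem~\ref{thm:main} cannot be
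improved.
\end{Rem}

\section{Duality and Interpolation}\label{sect:dual}

An \emph{index} is a finite, possibly empty, sequence
$\vec s=(s_1,\dots,s_l)$ of positive integers. Its \emph{length} is $l$
and its \emph{weight} is $s_1+\cdots+s_l$. There are $2^w$ indices of
weight at most $w$. Put
\[
   \varphi_s(z):=\frac{(1-q)^sz}{(1-z)^s},
   \qquad\text{so that}\qquad \varphi_s(q^k)=\frac{q^k}{[k]_q^s}.
\]

\begin{Def}
Set $Z(z;\emptyset):=1$, and recursively
\[
   Z(z;s,\vec u\,):=\sum_{k=1}^\infty\big\{
   \varphi_s(q^k)Z(q^k;\vec u\,)-\varphi_s(q^kz)Z(q^kz;\vec u\,)\big\}.
\]
\end{Def}

These functions are meromorphic on $\C$ and holomorphic for
$|z|<1/|q|$. They satisfy $Z(1;s,\vec u\,)=0$ and
\begin{equation}\label{Zrec}
   Z(z/q;s,\vec u\,)=Z(z;s,\vec u\,)-\varphi_s(z)Z(z;\vec u\,).
\end{equation}
Hence $Z(q^N;\vec s\,)=Z_N[\vec s\,]$ for $N\ge1$. If $(t_1,\dots,t_l)$
is the dual of the nonempty index $\vec s$ in the sense
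of~\cite[Section 4]{Bradley}, then for $|z|<1/|q|$ we have
\[
   Z(z;\vec s\,)=\sum_{k_1\ge\cdots\ge k_l\ge1}
   (-1)^{k_1+1}q^{k_1(k_1+1)/2}
   \prod_{i=1}^{k_1}\frac{1-zq^{1-i}}{1-q^i}\;
   \prod_{j=1}^l\frac{q^{(t_j-1)k_j}}{[k_j]_q^{t_j}}.
\]
To see this, note that both sides are holomorphic in that disk. At
$z=q^N$ the first product becomes $\qbinom{N}{k_1}$, and the two sides
agree by~\cite[Theorem 1]{Bradley}. So $Z(z;\vec s\,)$ is the
interpolation described in the Introduction.

The next theorem allows arbitrary complex constants in the relations.
For example, $V$ may be spanned by $1$, $\pi$ and any finite number of
the infinite series $\lim_{N\to\infty}Z_N[\vec s\,]$.

\begin{Thm}\label{thm:Z}
Let $w$ be a positive integer, and let $V\subset\C$ be a $K$-vector
space of finite dimension $v\ge1$. For every
$\alpha\in K^\times\setminus q^{\Z}$ outside at most
$32^{w+1}\lambda wv^5$ orbits, we have
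\[
   \sum_{\vec s}\eta_{\vec s}\,Z(\alpha;\vec s\,)\ne0
\]
whenever the $\eta_{\vec s}\in V$ are not all zero. The sum is over all
indices of weight at most $w$.
\end{Thm}

We need the corresponding statement for functions. Its proof is the
difference version of a standard argument for iterated integrals;
compare~\cite{DDMS}.

\begin{Prop}\label{prop:func}
For each index $\vec u$ of weight at most $w$, let $F_{\vec u}$ be
meromorphic on $\C^\times$. Suppose that $F_\emptyset=1$ and that
\[
   F_{s,\vec u}(z/q)=F_{s,\vec u}(z)\pm\varphi_s(z)F_{\vec u}(z),
\]
with a fixed choice of sign. Then the $F_{\vec u}$ are linearly
independent over $\C(z)$.
\end{Prop}
\noindent{\bf Proof.} Order the indices totally, so that shorter ones
precede longer ones. Suppose that there is a nontrivial relation
$\sum P_{\vec u}F_{\vec u}=0$. Choose one whose last index $\vec t$
with nonzero coefficient is as early as possible, and normalize it so
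that $P_{\vec t}=1$. Then $\vec t\ne\emptyset$. Replacing $z$ by $z/q$
and subtracting, we obtain
\[
   \sum_{\vec u}\Big\{P_{\vec u}(z/q)-P_{\vec u}(z)
   \pm\sum_s\varphi_s(z)P_{s,\vec u}(z/q)\Big\}F_{\vec u}(z)=0.
\]
This relation involves only indices preceding $\vec t$, so all its
coefficients vanish. For $\vec u$ of the same length as $\vec t$, it
follows that $P_{\vec u}(z/q)=P_{\vec u}(z)$, so $P_{\vec u}$ is
constant. Write $\vec t=(t_1,\vec u\,)$. Then
\[
   P_{\vec u}(z)-P_{\vec u}(z/q)=\pm\sum_sP_{s,\vec u}\,\varphi_s(z),
\]
where the constants $P_{s,\vec u}$ are not all zero. The right side has
exactly one pole on $q^{\Z}$. If $P_{\vec u}$ has no pole on $q^{\Z}$,
neither has the left side. Otherwise, let $a$ and $b$ be the least and
greatest exponents for which $P_{\vec u}$ has poles at $q^a$ and $q^b$.
Then the left side has poles at both $q^a$ and $q^{b+1}$. In either
case we have a contradiction. \eop

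\medskip
\noindent{\bf Proof of Theorem~\ref{thm:Z}.} Let $F$ be the column of
the $2^w$ functions $Z(z;\vec s\,)$. By~\eqref{Zrec}, it
solves~\eqref{system} with $A(z)^{-1}=I-\Phi(qz)$. Here $\Phi$ is the
nilpotent matrix whose entry in row $(s,\vec u\,)$ and column $\vec u$
is $\varphi_s$, its other entries being zero. The nonzero entries of
$A$ and $A^{-1}$ are, up to sign, products
$\varphi_{s_1}(qz)\cdots\varphi_{s_j}(qz)$ with $j\ge0$ and
$s_1+\cdots+s_j\le w$. We may therefore take $\delta=w$. The equation
$F(z)=A(z)^{-1}F(qz)$ shows that the poles of $F$ lie on $q^{\Z}$ and
have order at most $w$. Thus $m\le w$, and $q^{\Z}$ is the only
singular orbit.

Let $\eta_1,\dots,\eta_v$ be a basis of $V$. The $v2^w$ functions
$\eta_iZ(z;\vec s\,)$ solve the direct sum of $v$ copies of this
system. They are linearly independent over $K(z)$ by
Proposition~\ref{prop:func}. Corollary~\ref{cor:indep} now gives the
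bound $16\lambda\cdot2w\cdot(v2^w)^5$. \eop

\begin{Cor}
Let $w$ be a positive integer. Every subset of $K^\times$ that meets
infinitely many orbits contains an infinite sequence
$\alpha_1,\alpha_2,\dots$ such that $1$ and all the numbers
$Z(\alpha_i;\vec s\,)$, with $i\ge1$ and $\vec s$ nonempty of weight at
most $w$, are linearly independent over $K$.
\end{Cor}
\noindent{\bf Proof.} Choose the $\alpha_i$ one at a time by
Theorem~\ref{thm:Z}, taking for $V$ the span of $1$ and the values
already obtained. \eop

\section{Proof of Theorem~\ref{thm:main}}\label{sect:proof}

We construct a vector of polynomials that is parallel to a relation at
many points of $R$ exceptional orbits. Its logarithmic height grows
linearly in $R$. A determinant formed from it is nonzero
(Proposition~\ref{prop:nonzero}), and is small with an exponent that
grows quadratically in $R$ (Proposition~\ref{prop:small}). The product
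formula then bounds $R$.

Write $L:=\log(1/|q|)$, $\mu:=m+\delta$ and $(\sigma f)(z):=f(qz)$. We
begin by passing to a suitable subsystem.

Let $\sM$ be the $K(z)$-span, and $\Lambda$ the $K[z]$-span, of the
functions $f_1,\dots,f_n$. Call a $K(z)$-subspace $\sN\subset\sM$
\emph{stable} if $\sigma\sN=\sN$. By~\eqref{system}, $\sM$ is stable.
The $K[z]$-modules $\Lambda$ and $\Lambda/(\Lambda\cap\sN)$ are
finitely generated and torsion-free. Hence $\Lambda\cap\sN$ is a direct
summand of $\Lambda$, and is free of rank $\dim\sN$.

\begin{Def}
An \emph{integral basis} of a stable subspace $\sN$ is a $K[z]$-basis
of $\Lambda\cap\sN$, written as a column $g$. A regular point
$\alpha\in K^\times$ is a \emph{dependence point} of $\sN$ if the
components of $g(\alpha)$ are linearly dependent over $K$.
\end{Def}

Elements of $\Lambda$ have no poles at regular points, and two integral
bases differ by a matrix that is invertible over $K[z]$. So the
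definition makes sense and does not depend on $g$.

Every exceptional point $\alpha$ is a dependence point of $\sM$. For
let $c$ be as in Definition~\ref{def:exc}, and write $cF=Qg$, where $g$
is an integral basis of $\sM$ and $Q$ is a row of polynomials. Then
$Q(\alpha)g(\alpha)=0$. If $Q(\alpha)$ were zero, we would have
$cF=(z-\alpha)Q_1F$ with $Q_1\in K[z]^n$. The row $P=c-(z-\alpha)Q_1$
would then satisfy $PF=0$ and $P(\alpha)=c$, which is excluded.

Fix a finite nonempty set $\sS$ of orbits, each containing an
exceptional point. For stable $\sN$, let $R(\sN)$ be the number of
orbits in $\sS$ that contain a dependence point of $\sN$. Choose a
nonzero stable $\sN$ for which $R(\sN)/(\dim\sN)^2$ is largest, and put
$R:=R(\sN)$ and $r:=\dim\sN$. Then
\begin{equation}\label{slope}
   R(\sN')\le \frac{R\,(\dim\sN')^2}{r^2}
   \qquad\text{for every stable }\sN'.
\end{equation}
Taking $\sN'=\sM$ gives $\#\sS\le Rn^2/r^2$. Since $r\le n$, it is
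enough to prove that $R\le16\lambda\mu r^5$. We assume from now on that
\begin{equation}\label{assume}
   R>16\lambda\mu r^5 .
\end{equation}

Let $g$ be an integral basis of $\sN$, and write $g=WF$ with $W$ a
polynomial matrix. A projection of $\Lambda$ onto $\Lambda\cap\sN$
sends $F$ to $Ug$, with $U$ a polynomial matrix, and it extends to a
$K(z)$-linear projection of $\sM$ onto $\sN$. For $a\in\Z$,
iteration of~\eqref{system} gives $F(q^az)=A_a(z)F(z)$, where $A_a$ has
no poles at regular points. Applying the projection to
$g(q^az)=W(q^az)A_a(z)F(z)$, whose components lie in $\sN$, we find
\[
   g(q^az)=B_a(z)g(z),\qquad B_a(z):=W(q^az)A_a(z)U(z).
\]
The matrices $B_a$ have no poles at regular points. The components of
$g$ are linearly independent over $K(z)$, so $B_0=I$ and
$B_{a+j}(z)=B_j(q^az)B_a(z)$.

Choose a dependence point $\alpha$ of $\sN$ on each of the $R$ orbits,
together with a nonzero row $c_\alpha\in K^r$ such that
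$c_\alpha g(\alpha)=0$. For $x=q^a\alpha$ with $a\ge0$, put
$c_x:=c_\alpha B_{-a}(x)$. The rules for $B_a$ give
\begin{equation}\label{cx}
   c_x\ne0,\qquad c_x\,g(x)=0,\qquad
   c_{q^jx}B_j(x)=c_x\quad(j\ge0).
\end{equation}
In what follows, implied constants may depend on all the data chosen so
far, but not on $a$ or on the integer $N$ introduced below. Explicitly,
\[
   c_{q^a\alpha}=c_\alpha W(\alpha)\,
   A(\alpha)^{-1}A(q\alpha)^{-1}\cdots A(q^{a-1}\alpha)^{-1}\,U(q^a\alpha).
\]
Up to a scalar, $A(q^i\alpha)^{-1}$ is the value at $q^i\alpha$ of a
fixed polynomial matrix of degree at most $\delta$. Multiplication by
it raises the height of a vector by at most $\delta ih(q)+O(1)$.
Therefore
\begin{equation}\label{hcx}
   h(c_{q^a\alpha})\le\tfrac12\,\delta h(q)a^2+O(a+1).
\end{equation}

Let $N$ be a large multiple of $4r^2$, and define
\[
   \varepsilon:=\frac{(2r-1)R}{2r^2},\qquad
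   D:=(R-\varepsilon)N,\qquad
   \kappa:=\frac{\varepsilon^2}{8\mu}-\frac R2 .
\]
Both $D$ and $\varepsilon N/2$ are positive integers. Since
$\varepsilon\ge R/(2r)$, the assumption~\eqref{assume} implies that
$\varepsilon>2\mu$ and $\kappa>0$. The $RN$ points $q^a\alpha$ with
$0\le a<N$ will be called \emph{nodes}.

\begin{Lem}\label{lem:aux}
There is a nonzero row $P\in K[z]^r$ of degree less than $D$ such that
$P(x)\in Kc_x$ at every node $x$, and whose vector of coefficients has
height
\[
   h(P)\le r(r-1)(R+\delta/3)\,h(q)N^2+O(N).
\]
\end{Lem}
\noindent{\bf Proof.} We use Siegel's lemma in the following form
\cite{BomVaa}, \cite[Section 2.9]{BomGub}. If $M$ linear forms over $K$
in $M'>M$ unknowns have heights $h_1,\dots,h_M$, then they have a
nonzero common zero in $K^{M'}$ of height at most
\[
   \frac{1}{M'-M}\sum_{i=1}^M\big(h_i+\tfrac12\log M'\big)+C_K,
\]
where $C_K$ depends only on $K$.

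The condition at $x=q^a\alpha$ consists of $r-1$ linear equations in
the coefficients of $P$. They are obtained by equating to zero the
$2\times2$ minors of the rows $P(x)$ and $c_x$ that involve one fixed
nonzero entry of $c_x$. By~\eqref{hcx}, each has height at most
\[
   h(c_x)+Dh(x)\le h(q)\big(\tfrac12\delta a^2+RNa\big)+O(N).
\]
The sum of the heights of all the equations is thus at most
\[
   (r-1)R\,(\delta/6+R/2)\,h(q)N^3+O(N^2).
\]
There are $M=(r-1)RN$ equations in $M'=rD$ unknowns, and
$M'-M=RN/(2r)$. The lemma follows. \eop

\medskip
Fix a nonzero $b\in K[z]$, independent of $N$, such that $bB_j$ is a
polynomial matrix for $0\le j<r$. With $P$ as in Lemma~\ref{lem:aux},
define
\[
   \psi:=Pg,\qquad P_j(z):=b(z)P(q^jz)B_j(z)\quad(0\le j<r).
\]
Each $P_j$ is a row of polynomials of degree at most $D+O(1)$, and
\begin{equation}\label{Pjg}
   P_j\,g=b\,\sigma^j\psi .
\end{equation}
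Let $\Delta\in K[z]$ be the determinant with rows $P_0,\dots,P_{r-1}$.
Write $\|P\|$ for the largest absolute value of a coefficient of $P$.

\begin{Prop}\label{prop:nonzero}
If $N$ is large enough, then $\Delta\ne0$.
\end{Prop}

\begin{Prop}\label{prop:small}
Every coefficient of $\Delta$ has absolute value at most
$\|P\|^r\exp(-\kappa LN^2+O(N))$.
\end{Prop}

These two statements imply the theorem, as follows. Let $\gamma$ be a
nonzero coefficient of $\Delta$. For each place $\nu$ of $K$, let
$|\cdot|_\nu$ extend the usual absolute value on $\Q$, let $d_\nu$ be
the local degree, and define $\|P\|_\nu$ accordingly. From the
definition of the $P_j$ we have
\[
   |\gamma|_\nu\le C_\nu^N\,\|P\|_\nu^r,
\]
where $C_\nu\ge1$ is independent of $N$ and equals $1$ for all but
finitely many $\nu$. At the place given by $K\subset\C$ we use
Proposition~\ref{prop:small} instead. Since $\kappa>0$, the product
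formula yields
\[
   0=\sum_\nu d_\nu\log|\gamma|_\nu
   \le r\,[K:\Q]\,h(P)-\kappa LN^2+O(N).
\]
Insert the bound of Lemma~\ref{lem:aux}, divide by $LN^2$, and let
$N\to\infty$. This gives
\[
   \frac{\varepsilon^2}{8\mu}\le\frac R2+\lambda r^2(r-1)(R+\delta/3).
\]
Now $\lambda\ge1$, and $\delta\le R$ by~\eqref{assume}. Hence
\[
   \frac{(2r-1)^2R^2}{32\mu r^4}
   \le\lambda R\Big(\frac12+\frac43r^2(r-1)\Big)
   \le\frac{\lambda R\,r(2r-1)^2}{2}.
\]
Thus $R\le16\lambda\mu r^5$, contrary to~\eqref{assume}.

We turn to the two propositions. The second depends on a growth
estimate, which also justifies the remark made after
Definition~\ref{def:system}.

\begin{Lem}\label{lem:growth}
The number $m$ is finite. There is a nonzero holomorphic function
$\Theta$ on $\C^\times$ such that $\Theta F$ is holomorphic on
$\C^\times$ and
\[
   \log\max_i|\Theta(z)f_i(z)|
   \le\frac{\mu\,(\log|z|)^2}{2L}+O\big(1+\big|\log|z|\big|\big).
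\]
\end{Lem}
\noindent{\bf Proof.} If $A$ and $A^{-1}$ have no pole at $z$, then the
poles of $F$ at $z$ and $qz$ have the same order. Only finitely many
points $z$ fail this condition. Hence there is a compact annulus such
that every pole of $F$ can be moved into it by a power of $q$ without
change of order. The annulus contains finitely many poles, so $m$ is
finite.

By~\eqref{theta}, there are $\beta_1,\dots,\beta_m\in\C^\times$ such
that, with $\Theta(z):=\prod_i\theta(z/\beta_i)$, the column
$G:=\Theta F$ is holomorphic on $\C^\times$. It satisfies
$G(qz)=\beta z^{-m}A(z)G(z)$ for a constant $\beta\ne0$. In the maximum
norm, therefore,
\[
   |G(z)|\le C|z|^{\mu}|G(qz)|\quad\text{for large }|z|,\qquad
   |G(qz)|\le C|z|^{-\mu}|G(z)|\quad\text{for small }|z|.
\]
Put $y=\big|\log|z|\big|$. After $y/L+O(1)$ applications of the
appropriate inequality we reach a fixed compact annulus. The logarithms
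of the factors add up to $\mu y^2/(2L)+O(1+y)$. \eop

\medskip
\noindent{\bf Proof of Proposition~\ref{prop:nonzero}.} Since $P\ne0$,
we have $\psi\ne0$. Let $t$ be the largest integer such that
$\psi,\sigma\psi,\dots,\sigma^{t-1}\psi$ are linearly independent over
$K(z)$, and let $\sN'\subset\sN$ be their span. Then
$\sigma\sN'\subset\sN'$. Since $\sigma$ preserves dimension, $\sN'$ is
stable. If $t=r$, then $\Delta\ne0$ by~\eqref{Pjg}. Suppose that $t<r$.

Let $g'$ be an integral basis of $\sN'$, and write $g'=Yg$ with $Y$ a
$t\times r$ polynomial matrix. As $\Lambda\cap\sN'$ is a direct summand
of $\Lambda\cap\sN$, the matrix $Y(x)$ has rank $t$ for every $x\in K$.
For $j<t$ we have $P_jg\in\Lambda\cap\sN'$. So the matrix with rows
$P_0,\dots,P_{t-1}$ equals $QY$, where $Q$ is a $t\times t$ polynomial
matrix with $\det Q\ne0$. Some $t\times t$ minor of $QY$ is nonzero,
and it is divisible by $\det Q$. Therefore
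\begin{equation}\label{degQ}
   \deg\det Q\le tD+O(1),
\end{equation}
with an implied constant independent of $\sN'$.

Let $x=q^a\alpha$ with $0\le a<N-r$. For $j<r$ the point $q^jx$ is a
node, so $P_j(x)\in Kc_{q^jx}B_j(x)=Kc_x$ by~\eqref{cx}. Thus
$Q(x)Y(x)$, and with it $Q(x)$, has rank at most $1$. It follows that
$\det Q$ vanishes at $x$ to order at least $t-1$. Moreover,
\[
   Q(x)g'(x)=Q(x)Y(x)g(x)=0,
\]
because $c_xg(x)=0$. If $x$ is not a dependence point of $\sN'$, this
forces $Q(x)=0$, and the order of vanishing is at least $t$. Counting
zeros and using~\eqref{degQ}, we obtain
\[
   (N-r)\big(tR-R(\sN')\big)\le t(R-\varepsilon)N+O(1).
\]
Together with~\eqref{slope}, this gives
\[
   \varepsilon\le\frac{R(\sN')}{t}+O\Big(\frac1N\Big)
   \le\frac{(r-1)R}{r^2}+O\Big(\frac1N\Big).
\]
But $\varepsilon=(r-\tfrac12)R/r^2$, so this is impossible for large
$N$. \eop

\medskip
\noindent{\bf Proof of Proposition~\ref{prop:small}.} The function
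$\psi$ vanishes at every node, by Lemma~\ref{lem:aux} and~\eqref{cx}.
Put $k:=\varepsilon N/2$, so that $RN=D+2k$. Then
\[
   \Psi(z):=\frac{z^k\,\Theta(z)\psi(z)}{\prod_x(z-x)},
\]
with the product taken over the nodes, is holomorphic on $\C^\times$.
Let $\tau:=\varepsilon/(2\mu)$, and recall that $\tau>1$. We estimate
$\Psi$ on the two circles $\log|z|=\pm\tau LN$. On both of them,
Lemma~\ref{lem:growth} bounds the components of $\Theta g=W\Theta F$ by
$\exp(\mu\tau^2LN^2/2+O(N))$.

On the outer circle, the components of $P(z)$ are at most
$D\|P\||z|^D$ in absolute value, and
$\prod_x|z-x|\ge(|z|/2)^{RN}$. The total power of $|z|$ is therefore
$|z|^{-k}=\exp(-\varepsilon\tau LN^2/2)$.

On the inner circle, the components of $P(z)$ are at most $D\|P\|$ in
absolute value, and $|z|^k=\exp(-\varepsilon\tau LN^2/2)$. Since
$\tau>1$, we also have $|z|\le|x|/2$ for every node when $N$ is large,
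whence
\[
   \prod_x|z-x|\ge\prod_x\frac{|x|}{2}=\exp\big(-RLN^2/2+O(N)\big).
\]

Now $\mu\tau^2/2-\varepsilon\tau/2=-\varepsilon^2/(8\mu)$. On both
circles, and hence between them by the maximum principle, we get
\[
   |\Psi(z)|\le\|P\|\exp\big(-\kappa LN^2+O(N)\big).
\]
On a fixed compact subset of $\C^\times$ containing no zero of
$\Theta$, the factor $z^{-k}\prod_x(z-x)/\Theta(z)$ is at most
$e^{O(N)}$ in absolute value. So $\psi$ satisfies the same estimate
there.

Fix a circle $\Gamma$ centered at $0$, independent of $N$, such that
the first component $g_1$ of $g$ has no zero on $\Gamma$, and $\Theta$
has no zero on $q^j\Gamma$ for $0\le j<r$. By~\eqref{Pjg} and Cramer's
rule,
\[
   \Delta\,g_1=b\sum_{j=0}^{r-1}\Delta_j\,\sigma^j\psi,
\]
where the $\Delta_j$ are the cofactors of the first column of the
matrix defining $\Delta$. On $\Gamma$ we have
$|\Delta_j|\le\|P\|^{r-1}e^{O(N)}$, and consequently
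\[
   \max_\Gamma|\Delta|\le\|P\|^r\exp\big(-\kappa LN^2+O(N)\big).
\]
Since $\deg\Delta=O(N)$, Cauchy's inequalities give the same bound for
the coefficients of $\Delta$. \eop

\section{Strict Inequalities and Residue Classes}\label{sect:strict}

The $q$-analogs of multiple zeta values are usually defined by sums
with strict inequalities. They are the values at $z=1$ of the following
functions of Hurwitz type.

\begin{Def}
Set $H(z;\emptyset):=1$ and
\[
   H(z;s_1,\dots,s_l):=\sum_{k_1>\cdots>k_l\ge1}\;
   \prod_{j=1}^l\varphi_{s_j}(q^{k_j}z).
\]
\end{Def}

In the notation of~\cite[Section 6]{Bradley},
$H(1;\vec s\,)=\lim_{N\to\infty}Z_N^{>}[\vec s\,]$.

\begin{Thm}\label{thm:H}
Theorem~\ref{thm:Z} remains true with $H(\alpha;\vec s\,)$ in place of
$Z(\alpha;\vec s\,)$.
\end{Thm}
\noindent{\bf Proof.} The functions $H(z;\vec s\,)$ are meromorphic on
$\C$ and holomorphic for $|z|<1/|q|$. Separating the terms with $k_l=1$
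in $H(z/q;\vec u,s)$, we find that
\[
   H(z/q;\vec u,s)=H(z;\vec u,s)+\varphi_s(z)H(z;\vec u\,).
\]
After the indices are reversed, this differs from~\eqref{Zrec} only in
sign. Proposition~\ref{prop:func} allows either sign, so the proof of
Theorem~\ref{thm:Z} applies. \eop

\begin{Cor}
Let $p,\ell,w$ be integers with $|p|\ge2$, $\ell\ge2$ and $w\ge1$. For
all but at most $32^{w+1}w$ of the integers $i$ with $0<i<\ell$, the
$2^w$ numbers
\[
   \sum_{\substack{k_1>\cdots>k_l>0\\
   k_1\equiv\cdots\equiv k_l\equiv i\bmod\ell}}\;
   \prod_{j=1}^l\frac{p^{-k_j}}{(1-p^{-k_j})^{s_j}},
   \qquad l\ge0,\quad s_1+\cdots+s_l\le w,
\]
are linearly independent over $\Q$.
\end{Cor}
\noindent{\bf Proof.} Take $K=V=\Q$, $q=p^{-\ell}$ and
$\alpha=p^{\ell-i}$ in Theorem~\ref{thm:H}. \eop

\section{Final Remarks}

Theorem~\ref{thm:main} counts the exceptional orbits but does not
locate them. It shows that any sufficiently long list of orbits
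contains one on which all relations lift, but it decides no single
point named in advance. In particular, it says nothing about the values
$T_s(1)$ and $H(1;\vec s\,)$, which lie on the singular orbit.
Remark~\ref{rem:sharp} shows that a statement about an individual point
must use more about $F$ than the existence of a system~\eqref{system}.

The bound in Corollary~\ref{cor:poly} grows with the degree $e$, so we
do not obtain transcendence. In contrast with the theorems
of~\cite{Beukers,Philippon,AdaFav}, the relations and the points are
also confined to one number field at a time. We do not know whether
finitely many orbits suffice for relations of all degrees at once.

\end{document}
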